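\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\bJ}{\mathbf J}
\newcommand{\ep}{\epsilon}
\newcommand{\ub}{\bar u}
\newcommand{\Note}{\noindent{\it Note}. }

\begin{document}

\title{\large\bf Soft Edge Expansions to All Orders for Gap Probabilities and Powers of the
Characteristic Polynomial: the Gaussian and Laguerre $\beta$ Ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Forrester and Witte identified, for the GUE, the soft edge limit of the average of
$\prod_l(s-\lambda_l)^a$ with and without the constraint that no eigenvalue exceeds $s$.
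We obtain the complete asymptotic expansion of these averages for every $\beta>0$ and
every real $a\ge0$, in the Gaussian ensemble and uniformly in all Laguerre ensembles.
After a shift of the dimension $n$, only powers of $n^{-2/3}$ occur. Each term is a
differential operator with polynomial coefficients applied to the limit. The case $a=0$,
$\beta=1,2,4$ is a conjecture of Bornemann, previously established in this form only for
$\beta=2$ and ten terms. The proof rests on a linear partial differential equation
linking ensembles of consecutive dimensions.
\end{abstract}

\tableofcontents

\section{Introduction and Summary}

Let $\beta>0$ and write $\kappa=\beta/2$. The Laguerre and Gaussian $\beta$ ensembles are the
eigenvalue probability density functions
\begin{equation}\label{pdf}
\frac1C\prod_{l=1}^n w(\lambda_l)\prod_{j<k}|\lambda_k-\lambda_j|^\beta,\qquad
w(\lambda)=\begin{cases}
\lambda^{\kappa(p-n+1)-1}e^{-\kappa\lambda}\ \ (\lambda>0),& n-1<p<\infty,\\
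e^{-\kappa\lambda^2/2},& p=\infty .\end{cases}
\end{equation}
(The symbol $C$ stands for a constant whose value may change.) Let $\cN_s$ be the number of
eigenvalues exceeding $s$, and let $\chi$ be a function on $\{0,1,2,\dots\}$. We study
\begin{equation}\label{E}
\tilde E_{n,p}(s)=\Big\langle \chi(\cN_s)\prod_{l=1}^n|s-\lambda_l|^a\Big\rangle,\qquad a\ge0,
\end{equation}
for $s$ near the largest eigenvalue. With $a=0$ this includes the distribution of each of the
top eigenvalues and the generating function $\langle(1-\xi)^{\cN_s}\rangle$. With $a=\beta$ it
gives the eigenvalue density and the density of the largest eigenvalue, both in dimension $n+1$.

For the GUE, the choices $\chi(k)=\delta_{k,0}$ and $\chi(k)=e^{\pm i\pi ak}$ are, up to scale, the
averages $\tilde E_N$ and $F_N$ of Forrester and Witte \cite{FW}. Extending work of Tracy and
Widom \cite{TW}, they evaluated these in terms of Painlev\'e IV, and their soft edge limits in
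terms of Painlev\'e II. A Riemann--Hilbert treatment of the limit is given in \cite{WXZ}.

Corrections to the limit have been studied mostly for $a=0$. The rate $n^{-2/3}$ was proved for
unitary and orthogonal ensembles in \cite{EK,JM,Ma}, and the first correction for $\beta=2$ was
found by Choup \cite{Ch}. Bornemann \cite{B1,B3} then discovered that each correction is a linear
combination of derivatives of the limit, with polynomial coefficients not depending on $\xi$. He
proved this for $\beta=2$ and the first ten corrections, by a computer-assisted check at each
order, for $p=\infty$ or $p/n$ bounded. He conjectured that it holds at every order, uniformly in
$p$, and also for $\beta=1,4$. Liu, Mao and Zhang \cite{LMZ} have since shown that the largest
eigenvalue distribution of the GUE, and of other one-cut unitary ensembles, has an expansion to
all orders. They obtain the linear form for the first correction.

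For general $\beta$ the limit at $a=0$ is due to Ram\'{\i}rez, Rider and Vir\'ag \cite{RRV}, and
limits of integer moments of the characteristic polynomial to Desrosiers and Liu \cite{DL}.
Forrester and Trinh \cite{FT} found the centring which gives the density an $n^{-2/3}$ correction
when $\beta$ is even. On the evidence of the density at $\beta=6$, Forrester, Rahman and Shen
\cite{FRS} suggested that Bornemann's structures extend to the classical $\beta$ ensembles. We
know of no earlier expansion, or sharp rate, for the largest eigenvalue distribution at general
$\beta$.

To state our result put
\begin{equation}
\delta=\frac12+\frac{a-1}\beta,\qquad n'=n+\delta,\qquad p'=p+\delta,
\end{equation}
and, following \cite{B1},
\begin{equation}\label{par}
\mu=(\sqrt{n'}+\sqrt{p'})^2,\quad
h=\frac14\Big(\frac1{\sqrt{n'}}+\frac1{\sqrt{p'}}\Big)^{4/3},\quad
\sigma=\sqrt\mu\,(4h)^{1/4},\quad \tau=\frac{4\sqrt{n'p'}}{\mu}.
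\end{equation}
For $p=\infty$ we set $h=\frac14n'^{-2/3}$ and $\tau=0$. Let
$\phi(x)=\kappa^{-a}\Gamma(\kappa x+a)/\Gamma(\kappa x)$, and define
\begin{equation}\label{g}
g(x)=\lim_{k\to\infty}\frac{((x+k+\delta)/e)^{a(x+k+\delta)}}{\phi(x+1)\cdots\phi(x+k)} .
\end{equation}
By Stirling's formula the limit exists, $g(x)=\phi(x)g(x-1)$, and $g(x)\sim(x/e)^{ax}x^{a\delta}$
as $x\to\infty$. The scaled averages are
\begin{align}
W_{n,p}(t)&=\frac{(\mu/\sigma)^{a\delta}}{\sqrt{g(n)g(p)}}\,(s^{p-n}e^{-s})^{a/2}\,\tilde E_{n,p}(s),
& s&=\mu+\sigma t,\label{W}\\
W_{n,\infty}(t)&=\frac{n'^{\,a\delta/6}}{\sqrt{g(n)}}\,e^{-as^2/4}\,\tilde E_{n,\infty}(s),
& s&=2\sqrt{n'}+n'^{-1/6}t.\label{WG}
\end{align}
All prefactors equal $1$ when $a=0$. For $\chi$ of polynomial growth, and any $m$ and $M$, we prove
\begin{equation}\label{main}
W_{n,p}(t)=F(t)+\sum_{j=1}^mh^j\sum_{k=0}^{2j}P_{jk}(t,\tau)F^{(k)}(t)+O(h^{m+1}e^{-Mt})
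\end{equation}
(Prop.~\ref{pmain}), uniformly for $n-1<p\le\infty$ and $t$ bounded below. The expansion may be
differentiated. The limit $F$ does not depend on $p$. The $P_{jk}$ lie in
$\Q[t,\tau,a,1/\beta]$ and do not depend on $\chi$. With $P_j=\sum_kP_{jk}\partial_t^k$, the first
operator is
\begin{equation}\label{P1}
P_1=\frac{1-2\tau}{5}\,t^2\partial_t+\frac{\tau-3}{5\beta}\,\partial_t^2
+\frac{a}{5\beta}\Big((1-2\tau)a-(2+\tau)\Big(\frac\beta2-1\Big)\Big)t .
\end{equation}
Bornemann's conjecture follows, and so does the exact rate $n^{-2/3}$ of convergence to the
Tracy--Widom law on half-lines for every $\beta$ (Prop.~\ref{pcor}).

In Sect.~2 we deform (\ref{E}) by a rank one perturbation and derive a linear partial differential
equation for the result. It connects the ensembles $(n,p)$ and $(n-1,p-1)$, much as the shift
operators of \cite{FW} connect consecutive $\tau$-functions. In Sect.~3 we solve this connection
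formally, and in Sect.~4 we give the estimates which justify the formal solution. The expansion
is deduced in Sect.~5. Sect.~6 lists what remains open.

\section{A Linear Equation for the Deformed Average}

\subsection{The bidiagonal model}

Let $\gamma_x$ denote a random variable with density proportional to $c^{\kappa x-1}e^{-\kappa c}$ on
$c>0$. Its mean is $x$, and $\langle\gamma_x^a\rangle=\phi(x)$. Suppose that $p>n-1$ is finite, or that
$p$ is a positive integer less than $n$. Let $c_1,c_2,\dots$ be independent variables of this kind
with means
\begin{equation}
(\bar c_1,\bar c_2,\dots)=(p,\ n-1,\ p-1,\ n-2,\ \dots),
\end{equation}
the list stopping before its first zero. Note that $\sum_k\bar c_k=np$. Let $\bJ_k$ be the
symmetric tridiagonal matrix with zero diagonal and off-diagonal entries
$\sqrt{c_k},\sqrt{c_{k+1}},\dots$. The following is essentially the model of Dumitriu and Edelman.

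\begin{proposition}[\cite{DE,BV}]\label{pDE}
For $p>n-1$, the squares of the positive eigenvalues of $\bJ_1,\bJ_2,\bJ_3$ form the Laguerre
ensembles $(n,p)$, $(n-1,p)$, $(n-1,p-1)$ respectively. For integer $p<n$, those of $\bJ_1,\bJ_3$
form the ensembles $(p,n)$, $(p-1,n-1)$.
\end{proposition}

\begin{proof}
The positive eigenvalues are the singular values of the bidiagonal matrix with the same entries.
For $\bJ_1,\bJ_3$ with $p>n-1$ the claim is that of \cite{DE}. The other claims say that, for
$p>n$, the list of means $(n,p-1,n-1,\dots,1,p-n)$ also yields the ensemble $(n,p)$.

This list gives an $n\times(n+1)$ matrix with squared entries $\gamma_{n+1-i}$ at $(i,i)$ and
$\gamma_{p-i}$ at $(i,i+1)$. Clear its last column by rotating it against columns $n,n-1,\dots,1$ in
turn. The $j$th rotation merges a $\gamma_j$ and a $\gamma_{p-n}$ into a diagonal $\gamma_{p-n+j}$. For
$j<n$ it also splits the $\gamma_{p-n+j}$ above that entry in the ratio of the merged pair. By the
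beta--gamma relations the pieces are a $\gamma_j$ and a $\gamma_{p-n}$, independent of each other and
of the new diagonal entry. The outcome is the model of \cite{DE}.
\end{proof}

Accordingly we put $W_{n,p}=W_{p,n}$ for integer $p<n$. The determinants
$\Pi_k=\det(1-\bJ_k/\sqrt s)$ satisfy $\Pi_k=\Pi_{k+1}-c_k\Pi_{k+2}/s$, and
$\Pi_1=\prod_l(1-\lambda_l/s)$. For $x>0$ and real $y$ define
\begin{equation}\label{Pi}
\Pi=x\det\Big(1-\frac{\bJ_2}{\sqrt s}-\frac{yc_1}{xs}e_1e_1^T\Big)
=x\Pi_2-\frac{yc_1}{s}\Pi_3=x\Pi_1+(x-y)\frac{c_1}s\Pi_3 .
\end{equation}
Let $\cN$ be the number of negative eigenvalues of the matrix in (\ref{Pi}). Taking a Schur
complement shows that $\cN=\cN_s$ when $y=x$, and hence $\cN\le\cN_s$ when $y\le x$. As
$x\downarrow0$ with $y<0$, $\cN$ tends almost surely to the corresponding count for $\bJ_3$. The
deformed average is
\begin{equation}
H(s,x,y)=\langle\chi(\cN)|\Pi|^a\rangle,
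\end{equation}
which is homogeneous of degree $a$ in $(x,y)$.

\subsection{The differential equation}

\begin{proposition}\label{pPDE}
On $s>0$, $x>0$ we have $\cL_{n,p}H=0$ in the sense of distributions, where
\begin{equation}
\cL_{n,p}=s\partial_s+(x-y)\big(\kappa^{-1}y\partial_x\partial_y+p\partial_x+s\partial_y\big)+ny\partial_y .
\end{equation}
\end{proposition}

\begin{proof}
Put $\mathcal S_k=\kappa^{-1}c_k\partial_{c_k}+\bar c_k-c_k$. Integration by parts gives
$\langle\mathcal S_kG\rangle=0$ whenever $G$ and its derivative are polynomially bounded.

Let $G(s,X,Y)$ be smooth and substitute $X=x-c_1y/s$, $Y=x$. On such functions
$\partial_x=\partial_X+\partial_Y$ and $y\partial_y=c_1\partial_{c_1}=(X-Y)\partial_X$, while
$s\partial_s$ acquires the extra term $-(X-Y)\partial_X$. Hence
\[
\cL_{n,p}G=sG_s+(n-1)(X-Y)G_X+(x-y)\big(\mathcal S_1(G_X+G_Y)+c_1G_Y\big).
\]
Now $-yc_1=s(X-Y)$, and $xc_1G_Y=Y\big(p+\kappa^{-1}(X-Y)\partial_X\big)G_Y-x\mathcal S_1G_Y$. Therefore
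\begin{equation}\label{inter}
\cL_{n,p}G=\cL_{p,n-1}G+\mathcal S_1\big[xG_X-y(G_X+G_Y)\big],
\end{equation}
where $\cL_{p,n-1}$ acts in $(s,X,Y)$.

The recurrence for $\Pi_k$ gives $\Pi=X\Pi_3-Yc_2\Pi_4/s$, which is (\ref{Pi}) for the pair
$(p,n-1)$. So we may iterate (\ref{inter}) along the list of means. At the end $\Pi=X$, and the
remaining operator has second index $0$, so it annihilates functions of $X$. For smooth $f$ this
gives a pointwise identity
\[
\cL_{n,p}f(\Pi)=\sum_k\mathcal S_k[R_kf'(\Pi)],
\]
with $R_k$ polynomial in $x,y,1/s,c_1,c_2,\dots$. Take $f$ compactly supported away from $0$. Since
$\cN$ is locally constant where $\Pi\ne0$, the identity remains true with $f$ and $f'$ multiplied by
$\chi(\cN)$. Averaging gives $\cL_{n,p}\langle\chi(\cN)f(\Pi)\rangle=0$. Finally let $f(z)$ increase
to $|z|^a$ on $z\neq0$, and use dominated convergence.
\end{proof}

\Note For the limiting distribution of a spiked largest eigenvalue, an equation of this type is
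due to Bloemendal and Vir\'ag \cite{BV}. Finite $n$ analogues, and their relation to the quantum
Painlev\'e equations, are discussed by Rumanov \cite{Ru}.

\subsection{Edge variables}

From now on, unless stated otherwise, the parameters (\ref{par}) are evaluated at the midpoint
$(\hat n,\hat p)=(n'-\frac12,p'-\frac12)$. A subscript $\pm$ denotes evaluation at
$(\hat n\pm\frac12,\hat p\pm\frac12)$, so that $W_+=W_{n,p}$ and $W_-=W_{n-1,p-1}$. Put
$\ep=2\sqrt h$, $u=\sqrt{\hat n/\mu}$, $\ub=1-u$ and $v=\ub-u$. Then
\begin{equation}\label{ids}
\hat n\ub^2=\hat pu^2=\ep^{-3},\qquad \mu=\frac1{u^2\ub^2\ep^3},\qquad
\sigma=\frac1{u\ub\ep},\qquad\tau=4u\ub=1-v^2 .
\end{equation}
For $0\le\eta\le1$ set $x=\eta/u$, $x-y=(1-\eta)/\ub$ and $s=\mu+\sigma t$, and define
\begin{equation}\label{Phi}
\Phi(t,\eta)=\frac{\Lambda u^a(\mu/\sigma)^{a\delta}}{\sqrt{g(n)g(p)}}(s^{n+p}e^{-s})^{a/2}\chi(\cN)|\Pi|^a,
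\qquad\psi=\langle\Phi\rangle,\qquad \Lambda^4=\frac{\phi(n)\hat p^a}{\phi(p)\hat n^a}.
\end{equation}
The function $\psi$ is continuous in $\eta$. By (\ref{Pi}) and Prop.~\ref{pDE},
\begin{equation}\label{bv}
\psi(\cdot,1)=T_+W_+,\qquad\psi(\cdot,0)=T_-W_-,
\end{equation}
where
\begin{equation}\label{T}
(T_\pm f)(t)=\Lambda^{\pm1}\Big(\frac{\mu\sigma_\pm}{\sigma\mu_\pm}\Big)^{a\delta}
f\Big(\frac{\mu+\sigma t-\mu_\pm}{\sigma_\pm}\Big).
\end{equation}
At $\eta=u$ we have $\Pi=\Pi_2$. So for fixed $p-n>-1$ and fixed $t$,
\begin{equation}\label{mid}
\psi(t,u)=(1+o(1))\,W_{n-1,p}(t+o(1)),\qquad n\to\infty.
\end{equation}

\begin{proposition}\label{pedge}
With $\zeta=\eta-\frac12$, the function $\psi$ is a distributional solution of
$\partial_\zeta\psi=\cH\psi$ on $|\zeta|<\frac12$, where
\begin{gather}
\cH=-\ep\partial_t+\ep^2t\,\cE_a-\ep^3\Big(\frac{1-v^2}4\,t\partial_t+\kappa^{-1}\mathcal Q\Big),\label{H}\\
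\cE_a=-a\zeta-(\tfrac14-\zeta^2)\partial_\zeta,\qquad
\mathcal Q=(\zeta+\tfrac v2)\,\cE_{a-1}\big((\zeta+\tfrac v2)\partial_\zeta-a\big).\nonumber
\end{gather}
\end{proposition}

\begin{proof}
Use $x$ and $z=x-y$ as coordinates. Put $\nabla=\partial_x+\partial_z$,
$\cE=\frac12(z\partial_z-x\partial_x)$ and $L=ux+\ub z$. On functions homogeneous of degree $a$ we have
$z\partial_z=\cE+a/2$, and so
\[
\cL_{n,p}=s\partial_s+\frac a2(n+p-s)+\kappa^{-1}(z-x)\cE\nabla+\mu L(\ub\partial_x-u\partial_z)-(s-\mu)\cE .
\]
The factor $(s^{n+p}e^{-s})^{a/2}$ removes the second term. Consider functions $L^af(\eta)$ with
$\eta=ux/L$. Then $L(\ub\partial_x-u\partial_z)$ acts on $f$ as $u\ub\partial_\zeta$, and $\cE$ acts as
$\cE_a$. Also $z-x=L(u-\eta)/(u\ub)$ and $\nabla(L^af)=L^{a-1}(a+(u-\eta)\partial_\eta)f$, so
$(z-x)\cE\nabla$ acts as $\mathcal Q/(u\ub)$. Multiply by $u\ub\ep^3$ and use (\ref{ids}).
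\end{proof}

\section{Formal Theory}

\subsection{Operator series}

Let $\cM$ be the algebra of formal series $V=\sum_{k\ge0}\ep^kV_k$ in which $V_k$ is a differential
operator in $t$, of order at most $k$, with coefficients in $\Q[t,v,a,1/\kappa]$. Write $V^{[K]}$ for
the sum of the terms with $k\le K$. Let $\cM_j$ be the two-sided ideal in which $V_k$ has order at
most $k-j$, and is zero for $k<j$.

The derivation $\partial_*=\partial_{\hat n}+\partial_{\hat p}$ satisfies
\begin{equation}\label{dstar}
\partial_*(\ep^jv^i)=-\frac{\ep^{j+3}}{12}\big((j+3i)v^i+3(j-i)v^{i+2}\big).
\end{equation}
We let it act on the coefficients of a series, so that it maps $\cM$ to $\cM_3$. We also have
$\partial_*\mu=\sigma\ep$, $\partial_*\log\sigma=(1-3v^2)\ep^3/12$ and
$\partial_*\log(\sigma/\mu)=-\ep^3/6$. Hence the Taylor expansion of (\ref{T}) is the element
\begin{equation}\label{Tf}
T_\pm=\Lambda^{\pm1}e^{\pm\mathcal D/2}\,{\rm id}\in\cM,\qquad
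\mathcal D=\partial_*-\ep\partial_t-\frac{\ep^3}{12}\big((1-3v^2)t\partial_t+2a\delta\big).
\end{equation}
Here the last two terms of $\mathcal D$ act by left multiplication. Stirling's series for
$\log(\phi(n)/\hat n^a)$ contains only even powers of $1/(\kappa\hat n)$, with coefficients in $\Q[a]$.
Thus $\log\Lambda$ is a series in the quantities $\ep^{6i}(\ub^{4i}-u^{4i})$, $i\ge1$.

Let $S(\zeta)\in\cM$ be the solution of $S={\rm id}+\int_0^\zeta\cH S$. It is found order by order
in $\ep$, and its coefficients are polynomials in $\zeta$. Put
\begin{equation}
B_\pm=S(\pm\tfrac12)^{-1}T_\pm ,
\end{equation}
and let $\iota$ be the involution $(\ep,v)\mapsto(-\ep,-v)$.

\begin{proposition}\label{pB}
We have $\iota B_+=B_-$, and the coefficient of $\ep^k$ in $B_\pm$ has degree at most $2k/3$ in $v$.
The difference $B_+-B_-$ lies in $\cM_3$ and is $O(\ep^4)$. If $a=0$ then $B_\pm1=1$.
\end{proposition}

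\begin{proof}
The equation $\partial_\zeta S=\cH S$ is invariant under $\iota$ combined with $\zeta\mapsto-\zeta$.
Also $\iota$ changes the signs of $\mathcal D$ and $\log\Lambda$. This proves the first claim. In
$\cH$, $\mathcal D$ and $\log\Lambda$, each factor $\ep^3$ brings at most two powers of $v$, and no
other powers of $v$ occur. This proves the second. For $a=0$, both $S$ and $T_\pm$ fix constants.

Put $\mathsf D=\ep\partial_t$ and $\mathsf X=\ep^2t$. Modulo $\cM_3$ these commute and $\mathsf X^2=0$.
Hence
\[
S(\zeta)\equiv e^{-\zeta\mathsf D}\Big(1-\frac{a\zeta^2}2\mathsf X
+\Big(\frac{v^2\zeta}4-\frac{\zeta^3}3\Big)\mathsf{XD}\Big),\qquad
T_\pm\equiv e^{\mp\mathsf D/2}\Big(1\mp\frac{1-3v^2}{24}\mathsf{XD}\Big),
\]
and so $B_\pm\equiv1+\frac a8\mathsf X$. In particular $B_+-B_-\in\cM_3$. Moreover the coefficient of
$\ep^3$ in $B_\pm$ has order zero, so we can find it by acting on the function $1$. Up to $O(\ep^4)$,
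\[
S(\zeta)1=1-\frac{a\zeta^2}2\ep^2t+a\ep^3\Big(\frac{3-4\delta}6\zeta^3-\frac{2\delta-1}4v\zeta^2\Big),
\qquad T_\pm1=1\mp\frac{a\delta}{12}\ep^3 .
\]
Solving $S(\pm\frac12)B_\pm1=T_\pm1$ shows that the coefficient is $a(2\delta-1)v/16$ for both signs.
\end{proof}

\subsection{Solution of the difference equation}

For $U\in\cM$ write $U_\pm=e^{\pm\partial_*/2}U$.

\begin{proposition}\label{pU}
There is a series $U=1+\sum_{j\ge1}\ep^jU_j\in\cM$, with $U_j$ containing only the powers
$v^j,v^{j-2},\dots$, such that
\begin{equation}\label{diff}
B_+U_+=B_-U_- .
\end{equation}
If $a=0$ then $U1=1$.
\end{proposition}

\begin{proof}
Suppose that $U$ is a polynomial in $\ep$ of the stated form and of degree less than $j$, and that
\[
\mathcal F(U):=B_+U_+-B_-U_-=(B_+-B_-)\cosh(\partial_*/2)U+(B_++B_-)\sinh(\partial_*/2)U
\]
is $O(\ep^{j+3})$. By Prop.~\ref{pB} this holds for $j=1$ with $U=1$. Let $R$ be the coefficient of
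$\ep^{j+3}$. Since $\mathcal F(U)\in\cM_3$, the order of $R$ is at most $j$. Since $\iota U=U$, we have
$\iota\mathcal F(U)=-\mathcal F(U)$, so $R$ has the parity of $j$ in $v$.

Say that a series has excess at most $e$ if its coefficient of $\ep^k$ has degree at most $k+e$ in
$v$, for every $k$. These bounds add under products, and $\partial_*$ lowers them by at least one.
By Prop.~\ref{pB}, $B_\pm$ has excess at most $0$, and $B_+-B_-$ has excess at most $-2$ because
$\lfloor2k/3\rfloor\le k-2$ for $k\ge4$. The series $U$ has excess at most $0$. By (\ref{dstar}),
whose last term vanishes for $i=j$, $\partial_*U$ has excess at most $-3$. So $\mathcal F(U)$ has excess
at most $-2$, and $R$ has degree at most $j+1$ in $v$. By parity its degree is at most $j$.

Adding $\ep^jU_j$ to $U$ changes $\mathcal F(U)$ by $\partial_*(\ep^jU_j)+O(\ep^{j+4})$. By (\ref{dstar}),
the map $f\mapsto\ep^{-j-3}\partial_*(\ep^jf)$ preserves the span of $v^j,v^{j-2},\dots$. It is
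triangular there, with non-zero rational diagonal entries. So there is a unique $U_j$ of the stated
form which cancels $R$, and its order is at most $j$. If $a=0$ then inductively $R1=0$, so $U_j1=0$.
\end{proof}

\Note Continuing (\ref{H}) and (\ref{Tf}) through order $\ep^5$ gives
\[
B_+-B_-=-\frac{\ep^5}{120}\Big[(1-5v^2)t^2\partial_t+\frac{1+5v^2}\kappa\partial_t^2
+\frac{at}{2\kappa}\big(a(1-5v^2)+(\kappa-1)(3+5v^2)\big)\Big]+O(\ep^6).
\]
Hence $U_1=0$, and by (\ref{dstar}) $4U_2$ is the operator (\ref{P1}). For $a=0$ and $\beta=1,2,4$
this agrees with the tables in \cite{B3}, in the scaling used there. For $a=1$, $P_1{\rm Ai}$ is
independent of $\beta$, as it must be, since the mean characteristic polynomial is.

\section{Estimates at Finite $n$}

Fix $r$ and assume $|\chi(k)|\le C(1+k)^r$. If $a=0$ we also assume $\chi(0)=0$. This loses nothing,
because constant $\chi$ then gives constant $W_{n,p}$, and $U1=1$. We let $p$ be any real number
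greater than $n-1$, or any integer with $n/2\le p<n$. For large $n$ we then have
$\ep\asymp n^{-1/3}$, $\ub\ge\frac13$ and $u\asymp\sqrt{n/p}$.

We write $f=\cO(\ep^A)$ if, for all $M>0$ and real $t_0$, there are $C$ and $n_0$ with
\[
|f(t)|\le C\ep^Ae^{-Mt}\qquad(t\ge t_0,\ n\ge n_0),
\]
uniformly in $p$, $\chi$ and $\eta\in[0,1]$. Multiplication by a polynomial in $t$ preserves such
bounds. The letter $q$ denotes an exponent depending only on $\beta,a,r$, and $\|\cdot\|_b$ is the
$L^b$ norm of a random variable.

We use twice the following change of variables. For $c=\gamma_x$ and $z>0$,
\begin{equation}\label{lr}
\langle f(c/z)\rangle=\langle f(c)\,\mathcal R_x(c,z)\rangle,\qquad
\mathcal R_x(c,z)=z^{\kappa x}e^{-\kappa(z-1)c}.
\end{equation}
The factor $\mathcal R_x$ is analytic in $z$, and for complex $z$ with $|z-1|\le\frac14$,
\begin{equation}\label{lr2}
\|\mathcal R_x\|_2^2=\Big(\frac{|z|^2}{2\,{\rm Re}\,z-1}\Big)^{\kappa x}\le e^{2\kappa x|z-1|^2}.
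\end{equation}

\subsection{Moment bounds}

\begin{proposition}\label{pmom}
We have $\|\Phi\|_2=\cO(\ep^{-q})$, and $\partial_t^j\psi=\cO(\ep^{-q-j})$ for all $j$.
\end{proposition}

\begin{proof}
We first show that for even $b$ and every $M$,
\begin{equation}\label{mom}
(s^{n+p}e^{-s})^{1/2}\|\Pi_1\|_b\le Cn^{q_b}\,\Omega_{n,p}\,e^{-Mt},\qquad
\Omega_{n,p}=(n/e)^{n/2}(p/e)^{p/2},
\end{equation}
for $t\ge t_0$ and large $n$, with $q_b$ independent of $M$. By symmetry we may take $p>n-1$. In
proving (\ref{mom}) we may evaluate $\mu,\sigma,\ep,u$ at $(n,p)$ itself, since this alters $t$ by
$O(\ep)(1+|t|)$.

We use the duality formula \cite[Prop.~13.2.5 and Exercises 13.1]{Fo} (see also
\cite[Sect.~4]{FT}), normalised at $s=0$ by the Morris integral:
\begin{equation}\label{dual}
\Big\langle\prod_{l=1}^n(\lambda_l-s)^b\Big\rangle=\prod_{j=0}^{b-1}(1+j/\kappa)_n\
\Big\langle\prod_{j=1}^bz_j^{-n}(1+z_j)^pe^{-sz_j}\Big\rangle_{\rm circ}.
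\end{equation}
The last average is over $b$ points on the unit circle with density proportional to
$\prod_{j<k}|z_j-z_k|^{4/\beta}$. By rotation invariance and analyticity, we may replace each $z_j$ by
$\rho z_j$ for any $0<\rho<1$. Therefore
\[
s^n\|\Pi_1\|_b\le Cn^{q_b}(n/e)^n\rho^{-n}e^{s(1+\rho^2)/2}\max_{|z|=\rho}\,Y^{p/2}e^{-sY/2},
\qquad Y=|1+z|^2 .
\]
The maximum is at most $(p/es)^{p/2}$. For $t_0\le t\le0$ the choice $\rho^2=n/s$ then gives
(\ref{mom}).

For $t\ge0$ take $\rho=u(1-(M+1)\ep)$. Then $Y\ge\ub^2\ge p/s$, so the maximum is at $z=-\rho$, and
\[
s^n\|\Pi_1\|_b\le Cn^{q_b}(n/e)^ne^{f(\rho)+(s-\mu)\rho},\qquad f(\rho)=\mu\rho+p\log(1-\rho)-n\log\rho .
\]
Since $f'(\rho)=-\mu(\rho-u)^2/(\rho(1-\rho))$, (\ref{ids}) gives $f(\rho)\le f(u)+C$. Put
$\omega(s)=\Omega_{n,p}e^{s/2}s^{(n-p)/2}$. Then $(n/e)^ne^{f(u)}=\omega(\mu)$, and
$(\log\omega)'\ge\min(u,\frac12)\ge u(1-\ep)$ on $s\ge\mu$. As $u\ep(s-\mu)\ge t$, we obtain
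(\ref{mom}).

Suppose $a>0$. By (\ref{Pi}), $u\Pi=\eta\Pi_1+(1-\eta)(u/\ub)c_1\Pi_3/s$. Apply (\ref{mom}) to $\Pi_1$
and $\Pi_3$, with $b\ge2a$, noting that $\|c_1\|_b\le Cp$ and $up\,\Omega_{n-1,p-1}\le C\Omega_{n,p}$.
The asymptotics of $g$ give $(\mu/\sigma)^{a\delta}(g(n)g(p))^{-1/2}\le Cn^q\Omega_{n,p}^{-a}$, since
the extra powers of $p$ cancel. As $|\chi(\cN)|\le Cn^r$, the bound on $\Phi$ follows.

Suppose $a=0$. Then $\|\Phi\|_2^2\le Cn^{2r}\langle\cN_s\rangle$. By the Selberg normalisation of
(\ref{pdf}), the eigenvalue density is
\begin{equation}\label{dens}
\frac{\Gamma(\kappa)\kappa^{\kappa(n+p-1)}}{\Gamma(\kappa n)\Gamma(\kappa p)}\,
s^{\kappa-1}(s^{n+p-2}e^{-s})^\kappa\langle|\Pi_3|^\beta\rangle .
\end{equation}
By (\ref{mom}) and Stirling's formula, $\sigma$ times this is at most
$Cn^q(s/p)^{\kappa-1}e^{-\beta Mt}$. Integration in $t$ gives the bound on $\Phi$.

For the derivatives, note that $\cN$ and $\Pi$ depend on $s$ only through the ratios $c_k/s$. Apply
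(\ref{lr}) to every $c_k$, with $z=\tilde s/s$ and $\tilde s=\mu+\sigma\tilde t$. This continues
$H(\tilde s,x,y)$ analytically in $\tilde t$. We have $|z-1|\le Cu\ep^2|\tilde t-t|$ and
$npu^2\ep^4\le C\ep^{-2}$. Also the logarithmic $t$-derivative of $s^{n+p}e^{-s}$ is
$O(\ep^{-1}+\ep|t|)$. By (\ref{lr2}), $|\psi(\tilde t,\eta)|\le C\|\Phi(t,\eta)\|_2$ on the disc
$|\tilde t-t|\le\ep/(1+|t|)$. Cauchy's estimates complete the proof.
\end{proof}

\subsection{Dependence on the deformation parameter}

The bound just obtained allows each derivative in $t$ to cost $\ep^{-1}$, which is too much for
series in $\cM$ to be asymptotic. The improvement comes from the slow variation of $\psi$ in $\eta$.

\begin{proposition}\label{ppoly}
For each $d$ there are functions $\psi_i(t)=\cO(\ep^{i/4-q})$ such that
\[
\psi(t,\eta)=\sum_{i<d}\psi_i(t)\eta^i+\cO(\ep^{d/4-q}).
\]
\end{proposition}

\begin{proof}
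For $t>\ep^{-1/8}$ we may take $\psi_i=0$, by Prop.~\ref{pmom}. So let $|t|\le\ep^{-1/8}$, and put
$\ell=\lceil\ep^{-7/8}\rceil$. Define $x_0=y$, $x_1=x$ and $x_{k+1}=x_k-c_kx_{k-1}/s$, and set
\[
(X_j,L_j)=(u\ub)^{-j}\,(ux_{2j+1},\ x_{2j+1}-\ub x_{2j}),\qquad\text{so that }(X_0,L_0)=(\eta,1).
\]
Write $c_{2j+1}/s=\ub^2(1+u\alpha_j)$ and $c_{2j+2}/s=u^2(1+\ub\alpha_j')$. The recurrence becomes
\[
\binom{X_{j+1}}{L_{j+1}}=(\mathsf T+\mathsf B_j)\binom{X_j}{L_j},\qquad
\mathsf T=\begin{pmatrix}1&1\\0&1\end{pmatrix},\quad
\mathsf B_j=-\alpha_j\begin{pmatrix}1&-u\\1&-u\end{pmatrix}-\alpha_j'\begin{pmatrix}u&0\\1&0\end{pmatrix}.
\]
The $\mathsf B_j$ are independent. By (\ref{ids}), for $j<\ell$ and every $b$,
\[
|\langle\mathsf B_j\rangle|\le C((j+1)\ep^3+\ep^2|t|)\le C\ep^{15/8},\qquad
\|\mathsf B_j-\langle\mathsf B_j\rangle\|_b\le C\ep^{3/2}.
\]
Put $\mathsf R_j=\mathsf T^{-j}(\mathsf T+\mathsf B_{j-1})\cdots(\mathsf T+\mathsf B_0)$, so that
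$\mathsf R_{j+1}-\mathsf R_j=\mathsf T^{-j-1}\mathsf B_j\mathsf T^j\mathsf R_j$.

Fix $l\le\ell$ and measure matrices in the coordinates $(X/l,L)$. In these coordinates
$\mathsf T^{\pm j}$ is bounded for $j\le l$, and the norm of $\mathsf B_j$ grows by at most a factor
$l$. Separating the means and applying Burkholder's martingale inequality gives, for $j\le l$ and
$b\ge2$,
\[
\|\mathsf R_j-1\|_b\le C(l^2\ep^{15/8}+l^{3/2}\ep^{3/2})\max_{i<j}\|\mathsf R_i\|_b
\le C\ep^{1/8}\max_{i<j}\|\mathsf R_i\|_b .
\]
Hence $\|\mathsf R_l-1\|_b\le C\ep^{1/8}$. Let $G$ be the event that $|\mathsf R_l-1|\le\ep^{1/16}$, in the
$l$th coordinates, for all $l\le\ell$. It depends only on $c_1,\dots,c_{2\ell}$. As $b$ is arbitrary,
its complement has probability $O(\ep^A)$ for every $A$. By Prop.~\ref{pmom} the complement
contributes $\cO(\ep^A)$ to $\psi$.

On $G$ we have, for $1\le l\le\ell$ and complex $\eta$,
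\begin{equation}\label{XL}
X_l=\eta+l+O(\ep^{1/16}(l+|\eta|)),\qquad L_l=1+O(\ep^{1/16}(1+|\eta|/l)).
\end{equation}
For $0<\eta\le1$ the odd-indexed members of $x_1,\dots,x_{2\ell+1}$ are therefore positive. By the
recurrence the even-indexed ones are positive too. The ratios $x_{k+1}/x_k$ are the successive pivots
of the matrix in (\ref{Pi}). Taking Schur complements, we find
\[
\chi(\cN)|\Pi|^a=x_{2\ell+1}^a\,\Theta(c_{2\ell+1}\varrho(\eta)),\qquad
\varrho(\eta)=\frac{x_{2\ell}}{x_{2\ell+1}}=\frac1{\ub}\Big(1-\frac{uL_\ell}{X_\ell}\Big),
\]
where the function $\Theta$ depends only on $s$ and $c_{2\ell+2},c_{2\ell+3},\dots$. Applying (\ref{lr})
to $c_{2\ell+1}$ gives
\begin{equation}\label{good}
\langle\Phi(t,\eta)1_G\rangle=\Big\langle\Phi(t,1)1_G\Big(\frac{X_\ell(\eta)}{X_\ell(1)}\Big)^a
\mathcal R_{p-\ell}\Big(c_{2\ell+1},\frac{\varrho(1)}{\varrho(\eta)}\Big)\Big\rangle .
\end{equation}

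Now let $\eta$ be complex with $|\eta|\le\ep^{-1/4}$. By (\ref{XL}), $X_\ell\sim\ell$ and $L_\ell\sim1$.
Since $\det\mathsf R_\ell\sim1$,
\[
|\varrho(\eta)-\varrho(1)|=\frac u{\ub}\,\frac{|\det\mathsf R_\ell|\,|\eta-1|}{|X_\ell(\eta)X_\ell(1)|}
\le Cu\ep^{3/2}\le Cp^{-1/2}.
\]
By (\ref{lr2}), the right-hand side of (\ref{good}) is analytic in this disc and bounded by
$C\|\Phi(t,1)\|_2$. Its Taylor polynomial at $\eta=0$ has the required properties.
\end{proof}

\subsection{Justification of the formal solution}

Call a family $f$ {\it tame} if $(\ep\partial_t)^jf=\cO(\ep^{j/4-q})$ for all $j$. For tame $f$ and
$V\in\cM$ we have $\partial_t^i(\ep^kV_kf)=\cO(\ep^{k/4-q-i})$, and each $V^{[K]}f$ is tame. We write
$Vf\simeq\tilde V\tilde f$ if, for all $A$ and $i$,
\[
\partial_t^i(V^{[K]}f-\tilde V^{[K]}\tilde f)=\cO(\ep^A)\quad\text{for all large }K.
\]
Such relations between tame families may be multiplied on the left by elements of $\cM$. By
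Taylor's theorem, the operators (\ref{T}) act on tame families as their expansions (\ref{Tf}) do, in
the sense of $\simeq$.

\begin{proposition}\label{ptame}
The family $\psi(\cdot,\eta)$ is tame, and $\psi(\cdot,\eta)\simeq S(\eta-\frac12)\psi(\cdot,\frac12)$,
uniformly in $\eta$.
\end{proposition}

\begin{proof}
Fix $K$ and an odd $d\ge40K$. Let $\tilde\psi$ be the polynomial in $\eta$ of degree less than $d$
which agrees with $\psi$ at $d$ equally spaced points of $[0,1]$, including both ends. The midpoint is
one of these. Prop.~\ref{ppoly} gives
\[
\partial_\zeta^i\tilde\psi=\cO(\ep^{i/4-q}),\qquad\psi-\tilde\psi=\cO(\ep^{d/4-q}).
\]
Interpolate between the second bound and the derivative bounds of Prop.~\ref{pmom}, using the
Landau--Kolmogorov inequality on intervals of length $\ep^2$. This gives
\begin{equation}\label{close}
\partial_t^j(\psi-\tilde\psi)=\cO(\ep^{d/4-q-2j}).
\end{equation}
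The residual $\Delta=(\partial_\zeta-\cH)\tilde\psi$ is a polynomial in $\zeta$ of degree at most $d+1$.
By Prop.~\ref{pedge} it equals $(\partial_\zeta-\cH)(\tilde\psi-\psi)$ as a distribution. Its
coefficients are determined by its integrals against finitely many fixed test functions on
$|\zeta|<\frac12$. So (\ref{close}) gives $\partial_t^j\partial_\zeta^i\Delta=\cO(\ep^{K-q})$ for $j\le2K$
and all $i$.

Rewrite the definition of $\Delta$ as
\[
\frac s\mu\,\ep\partial_t\tilde\psi=-\partial_\zeta\tilde\psi+\ep^2t\,\cE_a\tilde\psi
-\kappa^{-1}\ep^3\mathcal Q\tilde\psi+\Delta,\qquad\frac s\mu=1+u\ub\ep^2t\ge\frac12 .
\]
The operators $\cE_a$ and $\mathcal Q$ raise degrees in $\zeta$ by at most $1$ and $2$. So
$\partial_\zeta^i\cE_a$ contains only derivatives of order at least $i-1$, and
$\partial_\zeta^i\mathcal Q$ only those of order at least $i-2$. Applying
$(\ep\partial_t)^j\partial_\zeta^i$ and inducting on $j$, we get
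\[
(\ep\partial_t)^j\partial_\zeta^i\tilde\psi=\cO(\ep^{(i+j)/4-q}+\ep^{K-q})\qquad(j\le2K,\ i\ge0).
\]
As $K$ is arbitrary, this and (\ref{close}) show that $\psi$ is tame.

Finally iterate $\tilde\psi=\psi(\cdot,\frac12)+\int_0^\zeta(\cH\tilde\psi+\Delta)$ a total of $K$ times.
The result is $S^{[K]}(\zeta)\psi(\cdot,\frac12)$, plus terms containing $\Delta$, plus terms carrying a
factor $\ep^k$ with $k\ge K$ and at most $K$ derivatives in $t$. Hence, for $i\le K$,
\[
\partial_t^i\big(\psi-S^{[K]}(\zeta)\psi(\cdot,\tfrac12)\big)=\cO(\ep^{K/4-q-i}).\qedhere
\]
\end{proof}

\section{Edge Scaling}

\subsection{The expansion}

\begin{proposition}[Main result]\label{pmain}
There are operators $P_j=\sum_{k=0}^{2j}P_{jk}\partial_t^k$, $j\ge1$, with
$P_{jk}\in\Q[t,\tau,a,1/\beta]$ of degree at most $j$ in $\tau$, and with $P_{j0}=0$ at $a=0$, having the
following property. Let $\beta>0$, $a\ge0$ and $|\chi(k)|\le(1+k)^r$. Then there is a smooth function
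$F$ on $\mathbb R$, depending only on $\beta,a,\chi$, such that for all $m,i\ge0$, $M>0$ and real $t_0$,
\begin{equation}\label{thm}
\Big|\partial_t^i\Big(W_{n,p}-F-\sum_{j=1}^mh^jP_jF\Big)\Big|\le Ch^{m+1}e^{-Mt}
\end{equation}
for $t\ge t_0$, $n\ge n_0$ and $n-1<p\le\infty$. Here $h$ and $\tau$ are as in (\ref{par}), and $C,n_0$
depend only on $\beta,a,r,m,i,M,t_0$. The operator $P_1$ is (\ref{P1}).
\end{proposition}

\begin{proof}
We keep the conventions of Sect.~4. By (\ref{bv}) and Prop.~\ref{ptame}, the families $W_\pm$ are
tame and $B_\pm W_\pm\simeq\psi(\cdot,\frac12)$. Multiplying by $(B_+U_+)^{-1}=(B_-U_-)^{-1}$ gives
\[
U_+^{-1}W_+\simeq U_-^{-1}W_- .
\]
From here on, an operator acting on $W_{n,p}$ or on its limit has $\ep,v$ evaluated at $(n',p')$. Put
$Y_{n,p}=(U^{-1})^{[K]}W_{n,p}$. We have shown that, for given $A$ and $i$ and all large $K$,
\[
\partial_t^i(Y_{n,p}-Y_{n-1,p-1})=\cO(n^{-A}).
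\]
Sum this along the diagonal $p-n=\alpha$, which stays in the allowed range of $p$ as $n$ increases.
It follows that $Y_{n,n+\alpha}$ converges to a limit $F_\alpha$, with
$\partial_t^i(Y_{n,p}-F_\alpha)=\cO(n^{1-A})$. By tameness the limit is the same for all large $K$, so it
is smooth. Comparing with $Y_{n_0,n_0+\alpha}$ shows that its derivatives are $\cO(1)$, for each
$\alpha$ and uniformly in $\alpha>-1$. Applying $U$, we obtain
\begin{equation}\label{WU}
W_{n,p}\simeq UF_{p-n}.
\end{equation}

Next we show that $F_\alpha$ does not depend on $\alpha$. Fix $\alpha>-1$. By (\ref{WU}),
$\psi(\cdot,\frac12)\simeq B_+W_+$ has bounded derivatives and tends to $F_\alpha$. By
Prop.~\ref{ptame}, $\psi(\cdot,u)$ also tends to $F_\alpha$. So (\ref{mid}) gives
$F_{\alpha+1}=F_\alpha$.

Now fix $n$ and let $p\to\infty$. The density of the variables $(\lambda_l-p)/\sqrt p$ tends pointwise
to the Gaussian case of (\ref{pdf}), with bounded moments. Also
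$(\mu+\sigma t-p)/\sqrt p\to2\sqrt{n'}+n'^{-1/6}t$. Using $g(p)\sim(p/e)^{ap}p^{a\delta}$, we find
$W_{n,p}\to W_{n,\infty}$. Derivatives converge too, since they are bounded uniformly in $p$. Take
$p=n+\alpha+k$ in (\ref{WU}) and let the integer $k$ tend to infinity. This gives
\[
W_{n,\infty}\simeq U|_{v=1}F_\alpha,\qquad \ep=n'^{-1/3}.
\]
Hence $F_\alpha=\lim_nW_{n,\infty}=:F$ for every $\alpha>-1$. For negative integers $\alpha$, the symmetry
$W_{n,p}=W_{p,n}$ gives $F_\alpha=F_{-\alpha}=F$.

It remains to remove the odd powers of $\ep$. Let $n,p$ be integers with ratio in $[\frac12,2]$.
Interchanging them fixes $W_{n,p}$ and $\ep$, and changes the sign of $v$. As $U_j$ has the parity of
$j$ in $v$, subtracting the two versions of (\ref{WU}) shows that $\sum_{j\ \rm odd}\ep^jU_jF\simeq0$.
Suppose $j$ is the least odd index for which the polynomial $v\mapsto U_jF$ is not zero. Divide by
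$\ep^j$ and let $n\to\infty$ with $p/n$ tending to any point of $(\frac12,2)$. Then $U_jF$ vanishes on an
interval of values of $v$, a contradiction.

So $U_jF=0$ for odd $j$. Put $P_j=4^jU_{2j}$. This has order at most $2j$, and is a polynomial of
degree at most $j$ in $v^2=1-\tau$. As $\ep^2=4h$, (\ref{WU}) and its Gaussian limit give (\ref{thm}).
\end{proof}

\subsection{Special cases}

\begin{proposition}\label{pcor}
\begin{enumerate}
\item[(i)] For every $\beta>0$, the distribution function and the density of the $k$th largest
eigenvalue have expansions (\ref{main}) about those of the $k$th point of the ${\rm Airy}_\beta$ process.
For the largest eigenvalue, the first correction is not identically zero for any $\tau\in[0,1]$.
\item[(ii)] The generating function $\langle(1-\xi)^{\cN_s}\rangle$ has the expansion (\ref{main})
uniformly in $0\le\xi\le1$, and the expansion may be differentiated in $t$ and $\xi$. In the variables
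$2^{2/3}t$ and $2^{-2/3}h$, the expansion for $\beta=4$ holds with the operators of $\beta=1$.
\item[(iii)] If $\chi\ge0$ is not identically zero, then neither is $F$, for any $a\ge0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Take $a=0$ and let $\chi$ be the indicator of $\{0,\dots,k-1\}$. The limit is identified by the
convergence theorem of \cite{RRV} for $p=\infty$. If $P_1F=0$, then (\ref{P1}) gives
$F'=C\exp\big(\beta(1-2\tau)t^3/(9-3\tau)\big)$, which is not a probability density on $\mathbb R$.

(ii) The $j$th derivative in $\xi$ of $(1-\xi)^k$ is at most $k^j$ in modulus. So Prop.~\ref{pmain}
applies to each such derivative, uniformly in $\xi$. By \cite{FR}, for $p\ge n$ the $\beta=4$ ensemble
$(n,p)$ consists, up to scale, of the even-numbered eigenvalues of the $\beta=1$ ensemble
$(2n+1,2p+1)$. The shifted parameters of the latter are twice those of the former. So $W_{n,p}(t)$
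for $\beta=4$ equals $W_{2n+1,2p+1}(2^{2/3}t)$ for $\beta=1$, with $\chi(k)$ replaced by
$\chi(\lfloor k/2\rfloor)$. The $P_j$ do not depend on $\chi$, so the two expansions agree term by term.

(iii) Suppose $\chi(k)>0$ and $F=0$, and take $p=n$. By (\ref{thm}), on a fixed interval the average
\[
\big\langle1_{\cN_s=k}\,|s^ne^{-s/2}\Pi_1/\Omega_{n,n}|^a\big\rangle
\]
is smaller than any power of $1/n$. By H\"older's inequality and (\ref{mom}), the same holds with
exponent $\beta$ in place of $a$. As in (\ref{dens}), that quantity is, up to powers of $n$, the density
of the $(k+1)$th largest eigenvalue of the ensemble $(n+1,n+1)$. This contradicts (i).
\end{proof}

\Note Part (ii), together with the form of the $P_j$, is the statement conjectured in \cite{B1,B3},
with no bound on the number of terms and no restriction on $p/n$. For $\beta=2$ and $p=\infty$,
Prop.~\ref{pmain} shows that the limits $\tilde E^{\rm soft}$ and $F^{\rm soft}$ of \cite{FW} exist, with
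all derivatives, for every real $a\ge0$. Every correction to them is then a polynomial-coefficient
combination of derivatives of the Painlev\'e II $\tau$-functions found there. The required shift is
$n'=n+a/2$.

\section{Conclusions -- A Programme}

We have expanded the average (\ref{E}) to all orders at the upper soft edge, for all $\beta>0$ and
$a\ge0$. The following cases are not covered by our proof.
\begin{itemize}
\item The range $-1<a<0$, which the finite $n$ results of \cite{FW} allow. Sect.~3 is polynomial in
$a$, but we lack an analogue of (\ref{mom}) for negative moments.
\item Uniformity as $t\to-\infty$. Our error bounds hold on half-lines $t\ge t_0$.
\item The smallest eigenvalue of the Laguerre ensemble, and the hard-to-soft edge transition. Here one
expects the same operators with $\sqrt n$ replaced by $-\sqrt n$, but the estimates of Sect.~4 would
have to be redone.
\item The Jacobi ensemble, for which the first task is to find the analogue of (\ref{inter}).
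\end{itemize}

\end{document}
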